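\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbf{C}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\OO{\mathcal{O}}
\newcommand\TT{\mathcal{T}}
\newcommand\NN{\mathcal{N}}
\newcommand\EK{\mathcal{E}}
\newcommand\Et{\widetilde{E}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\ff{\mathfrak{f}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fP{\mathfrak{P}}
\newcommand\Lalg{L^{\mathrm{alg}}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Quantitative nonvanishing of Hecke $L$-values modulo $p$}
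\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ be a Hecke character of an imaginary quadratic field for which
$s=0$ is critical, and fix a prime $p$ outside an explicit finite set; $p$ may
be split or inert. We count the ray class characters $\chi$ of conductor
$\mathfrak f$ for which the algebraic part of $L(0,\lambda\chi)$ is a unit at a
given place above $p$. We prove that there are at least
$N\mathfrak f^{1/2-\varepsilon}$ of them, for every large conductor
$\mathfrak f$ prime to $p$ and to the conductor of $\lambda$ whose ray class
number is prime to $p$. For almost all such prime conductors, one of these
characters has nearly maximal order. It follows that, for all but at most two of
our primes $p$, the exponent $1/2$ can be replaced by $3/4$ for infinitely many
prime conductors. Under the generalized Riemann hypothesis it can be replaced by
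$1$ for almost all of them. The proofs express Eisenstein--Kronecker series as
rational functions on an elliptic curve in characteristic $p$, and then apply
zero estimates.
\end{abstract}

\maketitle

\section{Introduction}
\label{section1}

Let $K\subset\C$ be an imaginary quadratic field, with ring of integers $\OO$,
discriminant $D$ and class number $h_K$. Let $\lambda$ be a Hecke character of
$K$ of conductor $\fc$, such that for $\alpha$ prime to $\fc$,
\begin{equation}
\label{eq:type}
\lambda((\alpha))=\nu(\alpha)\,\overline{\alpha}^{\,j}\alpha^{-k},
\qquad j\geq0,\quad k\geq1,
\end{equation}
where $\nu$ is a character of $(\OO/\fc)^\times$. By a theorem of Damerell, there
is a period $\Omega$ such that
\begin{equation}
\label{eq:Lalg}
\Lalg(\lambda\chi)=
\Bigl(\frac{2\pi}{\sqrt{|D|}}\Bigr)^{j}\,\frac{L(0,\lambda\chi)}{\Omega^{j+k}}
\end{equation}
is algebraic for every ray class character $\chi$. Up to complex conjugation,
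this accounts for all the critical values of Hecke $L$-functions of $K$. The case
$(j,k)=(0,1)$ contains the twisted central values of elliptic curves with complex
multiplication by $\OO$.

Fix a place $\fP$ of $\overline{\Q}\subset\C$ above a prime $p$. We assume
throughout that
\begin{equation}
\label{eq:hyp}
p\geq5,\qquad p>j+k+1,\qquad p\nmid h_K\cdot D\cdot N\fc ,
\end{equation}
and we take for $\Omega$ a period of a N\'eron differential at $\fP$ (see
Section~\ref{section3}). The Bloch--Kato conjecture relates the divisibility
of~\eqref{eq:Lalg} by $\fP$ to a Selmer group, and one expects many of these
numbers to be $\fP$-units. The problem treated in this article is to bound from
below
\begin{equation}
\label{eq:count}
\NN(\ff)=\#\{\chi\text{ of conductor exactly }\ff\mid
\Lalg(\lambda\chi)\text{ is a $\fP$-unit}\}.
\end{equation}

Much is known when $\ff$ runs through the powers of a fixed prime. The model is
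the theorem of Washington~\cite{Washington} on Dirichlet $L$-values, with its
second proof by Sinnott~\cite{Sinnott}. For imaginary quadratic fields, Sinnott's
method was developed by Lamplugh~\cite{Lamplugh} and by Kundu and
Lei~\cite{KunduLei}; see also~\cite{Tanaka}. Anticyclotomic towers were treated
by Hida~\cite{Hida}, Finis~\cite{Finis} and Hsieh~\cite{Hsieh}, and more recently
in~\cite{BHKO,BHTY}. These theorems do not apply when $\ff$ runs through primes.
For Dirichlet $L$-values, Burungale and Sun~\cite{BurungaleSun} showed that about
$F^{1/2}$ of the characters modulo $F$, at least, give a unit when
$p\nmid F\varphi(F)$. They obtain this exponent from the homology of modular
curves. There are also results on Dirichlet twists of modular forms in which the
modulus is allowed to vary~\cite{AshStevens,LeeSun}. We know of no earlier lower
bound for $\NN(\ff)$ that grows with a prime conductor $\ff$.

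Call an ideal $\ff\neq\OO$ \emph{admissible} if it is prime to $p\fc$, if $p$
does not divide $\varphi(\ff)=\#(\OO/\ff)^\times$, and if no prime of norm $2$
divides $\ff$ exactly once. The last condition is necessary for a character of
conductor $\ff$ to exist. Our main result, Theorem~\ref{thm:main}, is that for
\emph{every} admissible $\ff$,
\begin{equation}
\label{eq:main}
\NN(\ff)\geq c\cdot10^{-\omega(\ff)}\sqrt{N\ff}-1 .
\end{equation}
Here $\omega(\ff)$ is the number of primes dividing $\ff$, and $c>0$ is an
effective constant independent of $\ff$. In particular
$\NN(\ff)\geq N\ff^{1/2-\varepsilon}$ for large $\ff$.

For prime conductors $\fq$ we go further. For almost all admissible $\fq$, some
character counted by $\NN(\fq)$ has order at least $N\fq^{1-\varepsilon}$
(Theorem~\ref{thm:order}). Under the generalized Riemann hypothesis this gives
$\NN(\fq)\geq N\fq^{1-\varepsilon}$ for almost all admissible $\fq$
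(Corollary~\ref{cor:GRH}), and the exponent $1$ is optimal. Unconditionally, and
with at most two exceptions for $p$, we get $\NN(\fq)\geq N\fq^{3/4-\varepsilon}$
for infinitely many $\fq$ (Theorem~\ref{thm:34}). We do not prove that a positive
proportion of the twists are units.

The proof runs as follows. The number~\eqref{eq:Lalg} is a sum of values of an
Eisenstein--Kronecker series at torsion points of an elliptic curve. This series
is not meromorphic. We show in Section~\ref{section2} that modulo $\fP$ it
nevertheless agrees with a nonconstant rational function, at ordinary and
supersingular primes alike. For this we use the description of weight~$1$
Eisenstein series by slopes of chords, in the form given by
Khuri-Makdisi~\cite{KhuriMakdisi}. In Section~\ref{section3} we identify partial
$L$-values with the multiplicative Fourier coefficients of a fixed rational
function $g$. If few coefficients are nonzero, then a short linear combination of
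the functions $g(\beta T)$, with $\beta\in\OO$ small, has more zeros than poles.
This gives~\eqref{eq:main} in Section~\ref{section4}. Section~\ref{section5} uses
a zero estimate on powers of the elliptic curve, together with the action of
Frobenius.

\section{Eisenstein--Kronecker series as rational functions in characteristic $p$}
\label{section2}

Let $R\subset\overline{\Q}$ be the valuation ring of $\fP$, and let
$\F=\overline{\F}_p$ be its residue field. A tilde denotes reduction modulo
$\fP$.

\begin{definition}
\label{def:good}
A lattice $\Gamma\subset\C$ is \emph{good} if $\OO\Gamma=\Gamma$, and if
$x=\wp(z;\Gamma)$ and $y=\wp'(z;\Gamma)/2$ satisfy an equation
\begin{equation}
\label{eq:curve}
E:\ y^2=x^3+ax+b,\qquad a,b\in R,\quad 4a^3+27b^2\in R^\times .
\end{equation}
\end{definition}

Elliptic curves with complex multiplication have potentially good reduction, and
$p\geq5$, so every $\OO$-lattice is homothetic to a good one. In this section we
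fix a good lattice $\Gamma$ and identify $E(\C)$ with $\C/\Gamma$. Let $\TT$ be
the group of torsion points of order prime to $p$. Reduction identifies $\TT$, as
an $\OO$-module, with the corresponding subgroup of $\Et(\F)$. In particular, the
nonzero points of $\TT$ have coordinates in $R$.

Put $A=\operatorname{area}(\C/\Gamma)/\pi$. For $z\notin\Gamma$, define by
analytic continuation
\begin{equation}
\label{eq:EK}
\EK(z)=A^{-j}\sum_{\gamma\in\Gamma}
\frac{(\overline{z}+\overline{\gamma})^j}{(z+\gamma)^k\,|z+\gamma|^{2s}}
\Bigg|_{s=0}.
\end{equation}
Let $\zeta$ and $\sigma$ be the Weierstrass functions of $\Gamma$. There is a
unique constant $s_2$ for which
\begin{equation}
\label{eq:Z}
Z(z)=\zeta(z)-s_2z-\overline{z}/A
\end{equation}
is $\Gamma$-periodic. The odd function $Z$ is the Eisenstein series of
weight~$1$. For points $u,v\in E$ with $u,v,u+v\neq0$, let $m(u,v)$ be the slope
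of the line through $u$ and $v$, taking the tangent if $u=v$. The addition
formulas for $\zeta$ and $\wp$ read
\begin{equation}
\label{eq:slope}
m(u,v)=Z(u+v)-Z(u)-Z(v),\qquad m(u,v)^2=x(u)+x(v)+x(u+v).
\end{equation}

\begin{lemma}
\label{lem:integral}
We have $s_2\in R$, and $Z(T)\in R$ for all $T\in\TT-\{0\}$.
\end{lemma}
\begin{proof}
For $0\neq\alpha\in\OO$ we have $\sum_{t\in E[\alpha]}Z(z+t)=\alpha Z(\alpha z)$,
because the difference of the two sides is entire, periodic and odd. Apply
$\partial/\partial z$ and compare constant terms at $z=0$. This gives
\[
\sum_{0\neq t\in E[\alpha]}x(t)=(\alpha^2-N\alpha)\,s_2 .
\]
Taking $\alpha=\sqrt{D}$, we find $2Ds_2\in R$, so $s_2\in R$.

For the second assertion we use an identity from Section~3
of~\cite{KhuriMakdisi}. If $T$ has order $n$, then summing the first formula
of~\eqref{eq:slope} gives $nZ(T)=-\sum_{i=1}^{n-2}m(T,iT)$. Each of these slopes
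lies in $R$ by the second formula, and $p\nmid n$.
\end{proof}

It is classical that $\EK$ is a polynomial in $Z$, $x$ and $y$. We need the
degree and the leading coefficient of this polynomial. Write $R[x,y]$ for the
coordinate ring of~\eqref{eq:curve}, and regard $Z$ also as an indeterminate over
that ring.

\begin{lemma}
\label{lem:poly}
There is a polynomial $\Phi\in R[x,y][Z]$, of degree at most $j+1$ in $Z$, such
that
\[
\EK(T)=\Phi\bigl(x(T),y(T),Z(T)\bigr)\qquad\text{for all }T\in\TT-\{0\},
\]
and such that $\widetilde{\Phi}\notin\F$. In particular, $\EK(T)\in R$.
\end{lemma}
\begin{proof}
Put $\theta(z)=e^{-s_2z^2/2}\sigma(z)$, and let $z_0\in\C$ represent $T$. By the
generating function theorem of Bannai and Kobayashi (Theorem~1 in the
introduction of~\cite{BannaiKobayashi}, with $w_0=0$), the coefficient of
$z^{k-1}w^j$ in
\begin{equation}
\label{eq:gen}
e^{-w\overline{z_0}/A}\,\frac{\theta(z_0+z+w)}{\theta(z_0+z)\,\theta(w)}
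\end{equation}
is $(-1)^{j+k-1}\EK(T)/j!$. Let
$Z_0(z)=(\theta'/\theta)(z_0+z)-\overline{z_0}/A$. Then $Z_0(0)=Z(T)$ and
$Z_0'(z)=-\wp(z_0+z)-s_2$. By Taylor's formula, \eqref{eq:gen} equals
$\theta(w)^{-1}\exp\bigl(\sum_{n\geq1}Z_0^{(n-1)}(z)w^n/n!\bigr)$.

Define a derivation $\partial$ of $R[x,y][Z]$ by
\[
\partial x=2y,\qquad \partial y=3x^2+a,\qquad \partial Z=-x-s_2,
\]
and let $\Psi$ be the coefficient of $w^{j+1}$ in
\[
\frac{w}{\theta(w)}\,\exp\Bigl(\sum_{n\geq1}\partial^{n-1}Z\cdot\frac{w^n}{n!}\Bigr).
\]
The required identity then holds with
$\Phi=(-1)^{j+k-1}\,j!\,\partial^{k-1}\Psi/(k-1)!$.

By the usual recursion for the Laurent coefficients of $\wp$, the coefficient of
$w^n$ in $w/\theta(w)$ is a polynomial in $a,b,s_2$ whose denominators involve
only primes $\leq n+1$. Since $p>j+k+1$, both $\Psi$ and $\Phi$ have coefficients
in $R$.

Finally, $\Psi$ is $Z^{j+1}/(j+1)!$ plus terms of degree less than $j$ in $Z$.
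This shows that $\widetilde{\Phi}\notin\F$ if $k=1$. If $k\geq2$, then
$\partial^{k-1}\Psi$ has degree $j$ in $Z$, with leading coefficient
$-\partial^{k-2}(x+s_2)/j!$. That function has a pole of order $k$ at the origin,
with leading coefficient $\pm(k-1)!/j!\in R^\times$, so its reduction is not
constant.
\end{proof}

We now remove the nonholomorphic term of $Z$ by multiplying the argument by $p$.

\begin{proposition}
\label{prop:rho}
There is a function $\widetilde{\rho}\in\F(\Et)$, regular outside $\Et[p]$, such
that $Z(pT)$ reduces to $\widetilde{\rho}(T)$ for all $T\in\TT-\{0\}$. It has
degree at least $p$ over the subfield $[p]^*\F(\Et)$.
\end{proposition}
\begin{proof}
The function $\rho(z)=Z(pz)-pZ(z)=\zeta(pz)-p\zeta(z)$ is elliptic, with simple
poles on $E[p]$ and no others. By~\eqref{eq:slope},
\begin{equation}
\label{eq:rho}
\rho(T)=\sum_{i=1}^{p-1}m(T,iT).
\end{equation}
Consider the smooth model~\eqref{eq:curve} over the discrete valuation ring
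$R\cap\Q(a,b)$. The denominators of the slopes in~\eqref{eq:rho} are $2y$ and
$x-x\circ[i]$, for $2\leq i\leq p-1$. None of them vanishes identically on the
special fibre, so $\rho$ has no pole along that fibre. The model is regular, so
$\rho$ is a global section of the line bundle attached to the divisor $[p]^*(0)$.
Thus $\rho$ has a reduction $\widetilde{\rho}$ whose polar divisor is bounded by
$[p]^*(0)$, and $\rho(T)$ reduces to $\widetilde{\rho}(T)$ for $T\in\TT-\{0\}$.
By Lemma~\ref{lem:integral}, $Z(pT)\equiv\rho(T)\pmod{\fP}$.

Since $\F(\Et)$ has degree $p^2$ over $[p]^*\F(\Et)$, it remains to show that
$\widetilde{\rho}$ does not lie in this subfield. Suppose that
$\widetilde{\rho}=f\circ[p]$. Then $f$ has at most a simple pole at $0$ and no
other pole, so it is constant. Hence $Z$ is constant modulo $\fP$ on $\TT-\{0\}$,
and the constant is zero because $Z$ is odd. By~\eqref{eq:slope} we then have
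$\widetilde{y}(u)=\widetilde{y}(v)$ for all $u,v\in\TT-\{0\}$ with $u\neq\pm v$.
This is impossible, as $\TT$ is infinite.
\end{proof}

\begin{remark}
\label{rem:zeta}
The division values of $Z$ come from the universal vector extension of $E$;
see~\cite{Katz}. The existence of $\widetilde{\rho}$ reflects the fact that, in
characteristic $p$, this extension splits after pullback by $[p]$. A related zeta
function for ordinary curves appears in~\cite{Voloch}.
\end{remark}

\begin{theorem}
\label{thm:rational}
There is a nonconstant function $G\in\F(\Et)$, regular outside $\Et[p]$, such
that $\EK(pT)$ reduces to $G(T)$ for all $T\in\TT-\{0\}$.
\end{theorem}
\begin{proof}
Take $G=\widetilde{\Phi}(x\circ[p],\,y\circ[p],\,\widetilde{\rho})$. If $G$ were
a constant $c$, then $\widetilde{\Phi}-c$ would give a nonzero polynomial over
$[p]^*\F(\Et)$, of degree at most $j+1<p$, with $\widetilde{\rho}$ as a root.
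This contradicts Proposition~\ref{prop:rho}.
\end{proof}

\section{Hecke $L$-values as sums over torsion points}
\label{section3}

From now on we fix $\Omega$ so that $\Gamma=\Omega\OO$ is good. This determines
$\Omega$ up to $R^\times$, and it is the period used in~\eqref{eq:Lalg}. If $\fa$
is an integral ideal prime to $p$, then $\Omega\fa$ is also good, because an
isogeny of degree prime to $p$ is \'etale on smooth models. Moreover
$\Et[\fa]\cong\OO/\fa$.

\begin{definition}
\label{def:g}
Fix a generator $P$ of the $\OO$-module $E[\fc]$, and put
\begin{equation}
\label{eq:g}
g(T)=\sum_{v\in(\OO/\fc)^\times}\widetilde{\nu}(v)\,G(T+vP)\in\F(\Et).
\end{equation}
For an admissible ideal $\ff$, choose a generator $Q$ of $E[\ff]$, and write
$U=(\OO/\ff)^\times$. For a character $\xi:U\to\F^\times$, put
\begin{equation}
\label{eq:S}
S(\xi)=\sum_{u\in U}\xi(u)\,g(uQ).
\end{equation}
\end{definition}

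The function $g$ does not depend on $\ff$. The terms of~\eqref{eq:g} have their
poles in distinct cosets of $\Et[p]$, so these poles do not cancel. Therefore
\begin{equation}
\label{eq:gpoles}
g\text{ is nonconstant, and its poles lie in }\Et[p\fc].
\end{equation}
Since $p\nmid\#U$, we have the inversion formula
\begin{equation}
\label{eq:inversion}
g(uQ)=\frac{1}{\#U}\sum_{\xi}S(\xi)\,\xi(u)^{-1}.
\end{equation}

\begin{proposition}
\label{prop:L}
Let $\ff$ be admissible.
\begin{enumerate}
\item For every $\chi$ of conductor $\ff$, we have $\Lalg(\lambda\chi)\in R$.
\item Let $\xi:U\to\F^\times$ be a primitive character with $S(\xi)\neq0$. Then
there is a ray class character $\chi$ of conductor $\ff$ such that
$\Lalg(\lambda\chi)\in R^\times$, and such that $\chi((u))$ reduces to $\xi(u)$
for all $u\in\OO$ prime to $\ff$.
\end{enumerate}
In particular, $\NN(\ff)$ is at least the number of primitive $\xi$ with
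$S(\xi)\neq0$.
\end{proposition}
\begin{proof}
Put $\fm=\fc\ff$. Let $\chi$ have conductor $\ff$, and let $\chi_0$ be the
character $u\mapsto\chi((u))$ of $U$. Choose $\alpha_0\in\fm^{-1}$ such that
$\alpha_0\Omega$ represents $p(P+Q)$. After changing $\alpha_0$ by an element of
$\OO$, we may assume that it is a unit at all primes above $p$. Then
$\fb_0=\alpha_0\fm$ is an integral ideal prime to $p\fm$.

The integral ideals prime to $\fm$ in the ideal class of $\fm$ are the ideals
$\alpha\fm$ with $\alpha\in u\alpha_0+\OO$ and $u\in(\OO/\fm)^\times$. Each
occurs $\#\OO^\times$ times, and by~\eqref{eq:type},
\[
\lambda\chi(\alpha\fm)=\lambda\chi(\fb_0)\,\nu(u)\chi_0(u)\,
(\overline{\alpha}/\overline{\alpha_0})^{j}(\alpha/\alpha_0)^{-k}.
\]
Since $A=|\Omega|^2\sqrt{|D|}/(2\pi)$, the contribution of this ideal class
to~\eqref{eq:Lalg} is
\begin{equation}
\label{eq:partial}
\frac{\lambda\chi(\fb_0)\,\alpha_0^{k}}{\#\OO^\times\cdot\overline{\alpha_0}^{\,j}}
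\sum_{u\in(\OO/\fm)^\times}\nu(u)\chi_0(u)\,\EK\bigl(pu(P+Q)\bigr).
\end{equation}
The factor in front is a unit, because $p\geq5$ and a power of $\fb_0$ has a
generator prime to $p$. By Lemma~\ref{lem:poly} and Theorem~\ref{thm:rational},
the sum lies in $R$ and reduces to $S(\widetilde{\chi}_0)$. Any other ideal class
contains $\fm\fa^{-1}$ for some integral $\fa$ prime to $p\fm$. The same
computation with the good lattice $\Omega\fa$ shows that its contribution lies in
$R$. This proves (1).

For $\epsilon\in\OO^\times$ we have
$\EK(\epsilon z)=\overline{\epsilon}^{\,j}\epsilon^{-k}\EK(z)
=\nu(\epsilon)^{-1}\EK(z)$, and hence $g(\epsilon T)=g(T)$. So if $S(\xi)\neq0$,
then $\xi$ is trivial on $\OO^\times$. Its Teichm\"uller lift is therefore
$\chi_0$ for some ray class character $\chi$, which has conductor $\ff$ if $\xi$
is primitive. Let $\kappa$ run over the characters of the ideal class group. The
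sum $h_K^{-1}\sum_\kappa\kappa(\fm)^{-1}\Lalg(\lambda\chi\kappa)$
equals~\eqref{eq:partial}, which is a unit. As $p\nmid h_K$, one of the
$\Lalg(\lambda\chi\kappa)$ is a unit. This proves (2).
\end{proof}

\section{A zero estimate, and the square-root bound for all conductors}
\label{section4}

Fix an admissible ideal $\ff$, with prime divisors $\fq_1,\dots,\fq_\omega$. We
first introduce an operator that removes the imprimitive characters
from~\eqref{eq:inversion}.

\begin{definition}
\label{def:Delta}
Choose a nonzero point $t_l\in\Et[\fq_l]$ for each $l$. For
$I\subset\{1,\dots,\omega\}$ put $t_I=\sum_{l\in I}t_l$. For a function $f$, put
\[
\Delta f(T)=\sum_I(-1)^{\#I}f(T+t_I).
\]
Let $\mathcal{G}$ be the set of $T\in\Et[\ff]$ such that every $T+t_I$ generates
the $\OO$-module $\Et[\ff]$.
\end{definition}

\begin{lemma}
\label{lem:Delta}
We have $\#\mathcal{G}\geq3^{-\omega}N\ff$. If $\xi$ is an imprimitive character
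of $U$, and $f(uQ)=\xi(u)$ for $u\in U$, then $\Delta f$ vanishes on
$\mathcal{G}$.
\end{lemma}
\begin{proof}
The condition defining $\mathcal{G}$ can be tested on each primary component of
$T$. The proportion of $\fq_l$-components that satisfy it is $1-1/N\fq_l$ if
$\fq_l^2\mid\ff$, and $1-2/N\fq_l$ otherwise. In the second case $N\fq_l\geq3$,
so the proportion is always at least $1/3$.

An imprimitive $\xi$ factors through $(\OO/\ff\fq_l^{-1})^\times$ for some $l$.
If $uQ+t_l=u'Q$ with $u,u'\in U$, then $u'\equiv u\pmod{\ff\fq_l^{-1}}$. So the
terms of $\Delta f$ cancel in pairs.
\end{proof}

\begin{lemma}
\label{lem:poles}
Let $\beta_0,\dots,\beta_n\in\OO$ generate distinct ideals prime to $p\fc\ff$,
and let $f(T)=\sum_ic_i\,g(\beta_iT)$, where the $c_i\in\F$ are not all zero.
Then $\Delta f$ is nonconstant, and
\[
\deg\Delta f\leq2^\omega\deg g\cdot\sum_iN\beta_i .
\]
\end{lemma}
\begin{proof}
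The bound on the degree is clear, so we have only to find a pole. Discard the
terms with $c_i=0$, and let $\beta$ have the largest norm among the remaining
$\beta_i$. Let $W_1$ generate $\Et[\beta]\cong\OO/\beta\OO$. Multiplication by
$\beta$ is a bijection of $\Et[p\fc]$. So by~\eqref{eq:gpoles} there is a point
$W_2\in\Et[p\fc]$ such that $\beta W_2$ is a pole of $g$. Then $W=W_1+W_2$ is a
pole of $g(\beta T)$.

Suppose that $W$ is also a pole of $g(\beta_iT)$. Then
$\beta_iW_1\in\Et[p\fc]\cap\Et[\beta]=0$, so $\beta$ divides $\beta_i$. By the
choice of $\beta$ this forces $\beta_i=\beta$. Hence $W$ is a pole of $f$.

All the poles of $f$ are killed by the ideal $p\fc\prod_i\beta_i$, which is prime
to $\ff$. For $I\neq\emptyset$, the point $t_I$ is a nonzero point of $\Et[\ff]$,
so $W+t_I$ is not a pole of $f$. Therefore $\Delta f$ has a pole at $W$.
\end{proof}

\begin{theorem}
\label{thm:main}
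Assume~\eqref{eq:hyp}. There is an effective constant $c>0$, depending only on
$K$, $\lambda$ and $p$, such that every admissible ideal $\ff$ satisfies
\[
\NN(\ff)\geq c\cdot10^{-\omega(\ff)}\sqrt{N\ff}-1 .
\]
In particular, for every $\varepsilon>0$, we have
$\NN(\ff)\geq N\ff^{1/2-\varepsilon}$ for all but finitely many admissible $\ff$.
\end{theorem}
\begin{proof}
The constants $C_1,C_2,\dots$ below are positive and independent of $\ff$. Let
$n$ be the number of primitive $\xi$ with $S(\xi)\neq0$. By
Proposition~\ref{prop:L}, it is enough to bound $n$ from below.

The number of nonzero elements of norm at most $X$ in an ideal $\mathfrak{d}$ is
$2\pi X/(\sqrt{|D|}\,N\mathfrak{d})+O_K(\sqrt{X})$. By inclusion and exclusion,
the number of principal ideals of norm at most $X$ that are prime to $p\fc\ff$ is
at least
\[
C_1\,2^{-\omega}X-C_2\,2^{\omega}\sqrt{X}.
\]
We can therefore choose $\beta_0,\dots,\beta_n$ as in Lemma~\ref{lem:poles}, with
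$N\beta_i\leq C_3\,16^\omega(n+1)$.

Consider the $n$ linear equations
\[
\sum_{i=0}^nc_i\,\xi(\beta_i)^{-1}=0,
\qquad\xi\text{ primitive},\quad S(\xi)\neq0 .
\]
They have a nonzero solution $(c_0,\dots,c_n)$ in $\F$. Put
$f(T)=\sum_ic_i\,g(\beta_iT)$. By~\eqref{eq:inversion}, the function
$u\mapsto f(uQ)$ on $U$ is a linear combination of imprimitive characters. So
$\Delta f$ vanishes on $\mathcal{G}$, by Lemma~\ref{lem:Delta}. As $\Delta f$ is
nonconstant by Lemma~\ref{lem:poles}, we get
\[
3^{-\omega}N\ff\leq\#\mathcal{G}\leq\deg\Delta f
\leq C_3\deg g\cdot32^\omega(n+1)^2 .
\]
Thus $(n+1)^2\geq C_4\,96^{-\omega}N\ff$, which proves the first assertion. The
constant is effective, since the construction of $G$ bounds $\deg g$ in terms of
$j$, $k$, $p$ and $N\fc$. The second assertion follows from
$10^{\omega(\ff)}\ll_\varepsilon N\ff^{\varepsilon}$.
\end{proof}

\begin{corollary}
\label{cor:curve}
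Let $E$ be an elliptic curve over $K$ with complex multiplication by $\OO$ and
Hecke character $\psi$. Let $p\geq5$ be unramified in $K$, and suppose that $E$
has good reduction above $p$. Let $\Omega\OO$ be the period lattice of a model
that is minimal at $p$. Then for all large primes $\fq$ with
$N\fq\not\equiv1\pmod p$, there are $\gg\sqrt{N\fq}$ characters $\chi$ of
conductor $\fq$ for which $L(1,\overline{\psi}\chi)/\Omega$ is a $\fP$-unit.
\end{corollary}
\begin{proof}
Here $h_K=1$. Apply Theorem~\ref{thm:main} to $\lambda=\psi^{-1}$, for which
$(j,k)=(0,1)$ and $L(0,\lambda\chi)=L(1,\overline{\psi}\chi)$.
\end{proof}

\begin{remark}
\label{rem:credit}
The idea of studying $L$-values modulo $p$ through the dilates of a rational
function is Sinnott's~\cite{Sinnott}. A quantitative form of it for the
multiplicative group is in~\cite{BurungaleSun}. Counting zeros against poles is
also the standard way to bound the linear complexity of sequences attached to
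elliptic curves~\cite{HessShparlinski}. The exponent $1/2$ comes from dilating by
all of $\OO$. With rational integers alone, the norms $N\beta_i$ would be of size
$n^2$, and the exponent would be $1/3$.
\end{remark}

\section{Characters of large order, and bounds beyond the square root}
\label{section5}

In this section $\ff=\fq$ is an admissible prime whose norm is a rational prime
$q$. Thus $U=\F_q^\times$, and every nontrivial character of $U$ is primitive.
For $M$ prime to $p$, we write $\ord_M(p)$ for the order of $p$ modulo $M$.

Lemma~\ref{lem:poles} treats many dilates by small elements. We now need to treat
a bounded number of dilates by arbitrary elements of $\F_q^\times$. The next
lemma is an analog, uniform in $q$, of the independence theorems
of~\cite{Sinnott,Lamplugh}. Its proof uses the stabilizer argument from the
theory of zero estimates on group varieties~\cite{Philippon}.

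\begin{lemma}
\label{lem:indep}
For each $n\geq1$ there is a constant $C=C(g,n)$ with the following property. Let
$H\subset\Et(\F)$ be a subgroup of prime order $q>C$. Then there is a set
$\Sigma\subset\F_q^\times$, with $\#\Sigma\leq C$, such that the functions
\[
T\mapsto g(u_1T),\quad\dots,\quad T\mapsto g(u_nT)
\]
are linearly independent on $H-\{0\}$ whenever $u_1,\dots,u_n\in\F_q^\times$
satisfy $u_i/u_l\notin\Sigma$ for all $i\neq l$.
\end{lemma}
\begin{proof}
In this proof, ``bounded'' and ``large'' are meant in terms of $g$ and $n$. For
large $q$, the function $g$ has no pole on $H-\{0\}$. Suppose that there is a
nontrivial relation $\sum_ic_i\,g(u_iT)=0$ on $H-\{0\}$. After decreasing $n$, we
may assume that every $c_i$ is nonzero.

Let $\pi_i:\Et^n\to\Et$ be the projections, and embed $\Et^n$ in a projective
space $\mathbf{P}^M$ by the divisor $\mathcal{L}=3\sum_i\pi_i^*(0)$. Define the
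degree of a closed set to be the sum of the degrees of its irreducible
components. It is invariant under translation. A closed set of degree at most $d$
is cut out by forms of degree at most $d$. Hence, by B\'ezout's inequality, any
intersection of such sets has degree at most $d^M$; see~\cite{Heintz}.

The function $f=\sum_ic_i\,g\circ\pi_i$ is a nonzero section of a line bundle
that does not depend on the $c_i$. Let $\mathcal{P}$ consist of $0$ and the poles
of $g$. Let $W$ be the union of the zero locus of this section and the sets
$\pi_i^{-1}(\mathcal{P})$. Then $W$ has bounded degree, and it contains the group
$\Lambda=\{(u_1T,\dots,u_nT)\mid T\in H\}$ of order $q$.

The set $V=\bigcap_{\gamma\in\Lambda}(W-\gamma)$ contains $0$, is stable under
$\Lambda$, and has bounded degree. Since $q$ is a large prime, $\Lambda$
stabilizes each irreducible component of $V$. Let $V_0$ be a component through
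$0$. Its stabilizer $\bigcap_{v\in V_0}(V_0-v)$ again has bounded degree. So for
large $q$, the identity component $B$ of the stabilizer contains $\Lambda$. We
have found an abelian subvariety $B$ of bounded degree with
\[
\Lambda\subset B\subset V_0\subset W .
\]

Each $\pi_i(B)$ contains $H$, and hence equals $\Et$. So $B$ is not contained in
any $\pi_i^{-1}(\mathcal{P})$, and $f$ vanishes identically on $B$. The function
$g\circ\pi_1$ has a pole on $B$ along a translate of $B_1$, the reduced identity
component of $\ker(\pi_1|_B)$. Some $g\circ\pi_i$ with $i\neq1$ must have a pole
along the same divisor, and then $\pi_i(B_1)=0$. The image of $B$ under
$(\pi_1,\pi_i)$ is therefore an elliptic curve $Y\subset\Et^2$.

Let $e$ and $e'$ be the degrees of the two projections $Y\to\Et$. On $B$, the
divisor $\pi_1^*(0)$ is a sum of $e$ fibres of the map $B\to Y$. Hence
\[
e\leq\bigl(\pi_1^*(0)\cdot\mathcal{L}^{\dim B-1}\cdot B\bigr)\leq\deg B,
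\]
and likewise $e'\leq\deg B$. Compose the dual of the first projection with the
second projection. This gives an endomorphism $\tau$ of $\Et$, of degree $ee'$,
such that $ez'=\tau(z)$ for all $(z,z')\in Y$. In particular,
\begin{equation}
\label{eq:ratio}
e\cdot(u_i/u_1)\,T=\tau(T)\qquad\text{for all }T\in H .
\end{equation}
The degree is a positive definite quadratic form on $\operatorname{End}(\Et)$, so
the number of possible pairs $(e,\tau)$ is bounded. For $q>e$, each pair
determines at most one ratio $u_i/u_1$ through~\eqref{eq:ratio}. We take $\Sigma$
to be the set of these ratios.
\end{proof}

\begin{proposition}
\label{prop:order}
There is a constant $c'>0$, and for each $s\geq1$ there is a constant $C_s$, with
the following property. Let $m$ be a divisor of $q-1$ that is a product of $s$
distinct primes greater than $C_s$. Then some character $\chi$ of conductor
$\fq$, of order divisible by $m$, has $\Lalg(\lambda\chi)\in R^\times$. Moreover,
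\begin{equation}
\label{eq:orbit}
\NN(\fq)\geq c'\ord_m(p).
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:indep} with $n=2^s$ and $H=\Et[\fq]$, and put
$C_s=2C(g,n)+1$. Write $m=r_1\cdots r_s$. Since $r_l-1>2\,\#\Sigma$, we can choose
$v_l\in\F_q^\times$ of order $r_l$ such that neither $v_l$ nor $v_l^{-1}$ is the
$r_l$-primary component of an element of $\Sigma$. For $I\subset\{1,\dots,s\}$
put $u_I=\prod_{l\in I}v_l$. If $I\neq J$, then $u_I/u_J$ has $r_l$-primary
component $v_l^{\pm1}$ for some $l$, so it is not in $\Sigma$. Hence the function
\[
u\mapsto\sum_I(-1)^{\#I}g(u_IuQ)
=\frac{1}{q-1}\sum_\xi S(\xi)\,\xi(u)^{-1}\prod_{l=1}^s\bigl(1-\xi(v_l)^{-1}\bigr)
\]
is not identically zero. So some $\xi$ has $S(\xi)\neq0$ and $\xi(v_l)\neq1$ for
all $l$. Its order is divisible by $m$, and Proposition~\ref{prop:L} gives the
first assertion.

The curve $\Et$, its $\OO$-action and the function $g$ are defined over a finite
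field, with $p^d$ elements say, where $d$ is independent of $\fq$. The Frobenius
of this field preserves $\Et[\fq]$, so it sends $Q$ to $vQ$ for some $v\in U$.
Raising~\eqref{eq:S} to the power $p^d$ gives
\[
S(\xi)^{p^d}=\xi(v)^{-p^d}\,S\bigl(\xi^{p^d}\bigr).
\]
Thus $S$ is nonzero at all the characters $\xi^{p^{di}}$, for $i\geq0$. There are
at least $\ord_m(p)/d$ of these, which proves~\eqref{eq:orbit} with $c'=1/d$.
\end{proof}

It remains to find primes $q$ for which $m$ and $\ord_m(p)$ can be taken large.
The estimates needed are of a standard kind; compare~\cite{KurlbergPomerance}.
Given $X$ and $0<\delta<1/4$, and a prime $q\leq X$, let $m_q$ be the product of
the distinct primes greater than $X^\delta$ that divide $q-1$. It has at most
$1/\delta$ prime factors. So if $X$ is large in terms of $\delta$, and $m_q>1$,
then Proposition~\ref{prop:order} applies with $m=m_q$.

\begin{lemma}
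\label{lem:smooth}
Let $\varepsilon>0$, and let $r$ be either $1$ or a prime in $(X^{1/3},X^{1/2}]$.
If $X$ is large in terms of $\delta$, then the number of primes $q\leq X$ with
$q\equiv1\pmod r$ and $(q-1)/m_q>X^\varepsilon$ is
\[
\ll\frac{\delta}{\varepsilon}\cdot\frac{X}{r\log X},
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
Let $t$ denote a prime. We have
\[
\log\frac{q-1}{m_q}\leq\sum_{t\mid q-1,\ t\leq X^\delta}\log t
+\sum_{t^i\mid q-1,\ i\geq2}\log t .
\]
Sum this over the primes $q\leq X$ with $q\equiv1\pmod r$. By the
Brun--Titchmarsh inequality, the first sum contributes $O(\delta X/r)$, and the
terms of the second sum with $t^i\leq X^{1/4}$ contribute $O(X/(r\log X))$. For
the other terms, there are at most $X/\operatorname{lcm}(r,t^i)$ values of $q$,
and the total contribution is $o(X/r)$. Now divide by $\varepsilon\log X$.
\end{proof}

\begin{theorem}
\label{thm:order}
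Assume~\eqref{eq:hyp}, and let $0<\varepsilon<1$. For every admissible prime
$\fq$ outside a set of density zero, there is a character $\chi$ of conductor
$\fq$ and of order at least $N\fq^{1-\varepsilon}$ such that $\Lalg(\lambda\chi)$
is a $\fP$-unit. Moreover, for these $\fq$,
\[
\NN(\fq)\geq N\fq^{-\varepsilon}\,\ord_{N\fq-1}(p).
\]
\end{theorem}
\begin{proof}
Among the primes $\fq$ of norm at most $X$, we may ignore those of degree two and
those of norm less than $X^{2/3}$. By Lemma~\ref{lem:smooth} with $r=1$, all but
$O(\delta\varepsilon^{-1}X/\log X)$ of the others satisfy
\[
(q-1)/m_q\leq X^{\varepsilon/2}\leq q^{3\varepsilon/4}.
\]
The kernel of $(\Z/(q-1)\Z)^\times\to(\Z/m_q\Z)^\times$ has at most $(q-1)/m_q$
elements, so $\ord_{m_q}(p)\geq q^{-3\varepsilon/4}\ord_{q-1}(p)$. For large $X$,
Proposition~\ref{prop:order} now gives both assertions for these $\fq$. The
exceptional set thus has upper density $O(\delta/\varepsilon)$, and $\delta$ is
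arbitrary.
\end{proof}

\begin{corollary}
\label{cor:GRH}
Assume~\eqref{eq:hyp} and the generalized Riemann hypothesis for Dedekind zeta
functions, and let $\varepsilon>0$. Then $\NN(\fq)\geq N\fq^{1-\varepsilon}$ for
every admissible prime $\fq$ outside a set of density zero.
\end{corollary}
\begin{proof}
Under this hypothesis, Theorem~2(3) of~\cite{KurlbergPomerance} states that the
order of $p$ modulo the prime-to-$p$ part of $q-1$ exceeds $q^{1-\varepsilon/2}$
for all but $o(X/\log X)$ primes $q\leq X$. Combine this with
Theorem~\ref{thm:order}, applied with $\varepsilon/2$.
\end{proof}

For our last result we use a theorem of Heath-Brown
(Theorem~1 of~\cite{HeathBrown}): given three distinct primes, the number of
primes $r\leq Y$ that have one of the three as a primitive root is
$\gg Y/\log^2Y$. It follows that every prime $p$, with at most two exceptions,
has the following property:
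\begin{equation}
\label{eq:artin}
\begin{gathered}
\text{for arbitrarily large $Y$, there are at least $Y/\log^3Y$ primes}\\
\text{$r\in(Y,2Y]$ that have $p$ as a primitive root.}
\end{gathered}
\end{equation}
According to the recent preprint~\cite{OpenAI}, there are no exceptions. We do
not rely on this.

\begin{theorem}
\label{thm:34}
Assume \eqref{eq:hyp} and~\eqref{eq:artin}, and let $\varepsilon>0$. Then
$\NN(\fq)\geq N\fq^{3/4-\varepsilon}$ for infinitely many primes $\fq$ of $K$.
\end{theorem}
\begin{proof}
We may assume that $\varepsilon$ is small, and it is enough to obtain the
exponent $3/4-O(\varepsilon)$. Take a large $Y$ as in~\eqref{eq:artin}, let
$\mathcal{R}$ be the corresponding set of primes $r$, and put
$X=Y^{2+\varepsilon}$. Consider the pairs $(r,q)$, with $r\in\mathcal{R}$ and
$q\in(X/2,X]$ prime, such that
\[
q\equiv1\pmod{r|D|},\qquad q\equiv2\pmod p .
\]
Such a $q$ splits in $K$, and the primes above it are admissible. By the
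Bombieri--Vinogradov theorem, the number of pairs is
\[
\gg_{p,D}\frac{X}{\log X}\sum_{r\in\mathcal{R}}\frac1r .
\]
Fix $\delta$ small enough in terms of $\varepsilon$, $p$ and $D$. By
Lemma~\ref{lem:smooth}, at least half of the pairs satisfy
$m_q\geq(q-1)X^{-\varepsilon}$. Each $q$ occurs in at most two pairs, so this
leaves $\gg X/\log^4X$ primes $q$.

We discard two further sets of $q$. The first consists of those for which $m_q$
has a prime factor $t$ with $\ord_t(p)<t^{1/2-\varepsilon}$. A prime $t\leq z$
with this property divides $\prod_{i\leq z^{1/2-\varepsilon}}(p^i-1)$, so there
are $O_p(z^{1-2\varepsilon})$ of them. Summing $X/t$ over those with $t>X^\delta$
shows that the first set has $O(X^{1-2\varepsilon\delta})$ elements. The second
set consists of the $q$ for which $m_q$ has two prime factors $t\neq t'$ with
$\gcd(t-1,t'-1)>X^{\varepsilon\delta^2}$. Its size is at most
\[
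\sum_{d>X^{\varepsilon\delta^2}}X\,
\Bigl(\sum_{t\leq X,\ t\equiv1\bmod d}\frac1t\Bigr)^2
\ll X^{1-\varepsilon\delta^2}\log^2X .
\]
So for large $Y$, some pair $(r,q)$ remains.

For this pair, $r$ divides $m_q$, and $\ord_{m_q}(p)$ is the least common
multiple of the numbers $\ord_t(p)$ for $t\mid m_q$. A least common multiple is
at least the product of the numbers divided by the product of their pairwise
greatest common divisors. There are at most $\delta^{-2}$ pairs, so
\[
\ord_{m_q}(p)\geq X^{-\varepsilon}\,(r-1)\,(m_q/r)^{1/2-\varepsilon}
\geq q^{3/4-O(\varepsilon)} .
\]
The theorem follows from~\eqref{eq:orbit}.
\end{proof}

\end{document}
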